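\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\tr}{\operatorname{tr}}

\title{A converse to the black box of regularity structures:\\
local interface flows are KPZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

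\begin{document}
\maketitle

\begin{abstract}
Regularity structures turn a subcritical singular SPDE into a Markov evolution. We prove a converse for one-dimensional interfaces. Consider a stochastic flow of $\R^d$-valued interfaces which is local, homogeneous, invariant under height shifts and Lipschitz in its initial condition. Suppose that at small scales it has non-degenerate fluctuations of Brownian size and approaches the linear heat flow at some polynomial rate. We show that it is the renormalised solution of a system of KPZ equations. We assume no equation, no driving white noise, no invariant measure and no differentiability. For this class of dynamics, this proves the form of the weak universality conjecture according to which the KPZ equation is the only way out of the Edwards--Wilkinson fixed point. The proof also identifies the limits of discrete models that satisfy the corresponding bounds uniformly.
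\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A singular SPDE is solved in two stages. One builds finitely many renormalised iterated integrals of the noise, which form a model, and one then runs a deterministic fixed point argument on top of them \cite{Hai14}. With \cite{BHZ,CH,BCCH} this became a black box that accepts a large class of subcritical equations. Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT} showed that the Feynman diagrams of the first stage can be traded for a spectral gap inequality. Bruned and Nadeem \cite{BN} carried the algebraic identities behind that argument over to decorated trees, with a simpler general black box as their goal. General convergence theorems of this kind are now available \cite{HS,BH}.

These results lead from an equation to a Markov evolution. The interest of the equations rests on a belief that goes the other way: they should exhaust the local evolutions that look Gaussian at small scales. For interfaces this is the weak universality conjecture. In its renormalisation group form, it says that the KPZ equation is the only trajectory leaving the Edwards--Wilkinson fixed point, that is, the stochastic heat equation; see the introduction of \cite{HQ}.

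The evidence for this consists of convergence theorems for given families of models, such as exclusion processes \cite{BG}, stationary conservative systems \cite{GJ,GP}, continuum growth equations \cite{HQ,HX} and discrete growth rules \cite{AC}. Related results for other equations include \cite{Duch,GT}. There are also characterisations of particular limiting objects: energy solutions \cite{GP}, renormalised models \cite{Tem} and the critical stochastic heat flow \cite{Tsai}. In these works a microscopic rule, a nonlinearity or a formula for the moments is part of the hypotheses. We know of no result that derives a singular SPDE from locality, symmetry and small scale behaviour alone. In finite dimensions the analogous statement is classical: sufficiently regular Brownian flows are generated by stochastic differential equations \cite{Bax,Kun}.

In this work we prove such a result for interfaces. Let $\Phi_{s,t}$ be a stochastic flow with independent increments acting on functions $v:\R/\Z\to\R^d$. Suppose that its law is translation invariant and that it commutes with the addition of constants. Suppose that, on short time intervals, it is Lipschitz in $v$ and depends only on the initial condition and the randomness within diffusive distance. Suppose finally that $\Phi_{s,t}(0)$ is of size $(t-s)^{1/4}$, is non-degenerate, and that for some $\theta>0$
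\[
\Phi_{s,t}(v)=e^{(t-s)\partial_x^2}v+\Phi_{s,t}(0)+O\big((t-s)^{1/4+\theta}\big)
\]
for $v$ of Brownian regularity. The precise hypotheses are Assumptions~\ref{a:small}--\ref{a:nondeg}. Our main result, Theorem~\ref{t:main}, states that $\Phi$ then carries a space-time white noise $\xi$ and coincides, up to explosion, with the renormalised solution of
\begin{equation}\label{e:intro}
\partial_tu=\partial_x^2u+\Gamma(\partial_xu,\partial_xu)+b\,\partial_xu+c+\sigma\xi
\end{equation}
for a unique symmetric bilinear map $\Gamma$, matrix $b$, vector $c$ and positive definite matrix $\sigma$. Conversely, every such system satisfies the hypotheses. A class of dynamics defined by inequalities alone is therefore finite-dimensional, and it is exactly what the black box produces. For scalar, monotone and reflection symmetric flows the Lipschitz hypothesis is automatic, and the only possibilities are the linear equation and the Cole--Hopf solution of the KPZ equation (Corollary~\ref{c:scalar}). Theorem~\ref{t:seq} is a version for sequences of discrete models.

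We now describe the mechanism. Write $\Psi^g$ for the flow of \eqref{e:intro} with couplings $g=(\Gamma,b,c)$. Suppose that, in the natural units of the length scale $\ell$, one time step of $\Phi$ differs from one step of $\Psi^g$ by at most $\eta=\ell^\theta$. We show that, after adjusting $g$, the error at the larger scale $\ell^{1-\delta}$ is still essentially $\eta$. The exponent $\theta$ has then been multiplied by a fixed factor larger than one. After finitely many repetitions the errors are summable in time, and $\Phi=\Psi^g$.

The fluctuating part of the error obeys the central limit scaling and does not grow. Its conditional mean is an unknown local functional $\dd$ of the interface, and this can grow. Under a Gaussian law, the average of $\dd$ is a smooth function of the local slope however rough $\dd$ is, because one can differentiate in Cameron--Martin directions. The terms of order zero, one and two in the slope are absorbed into $c$, $b$ and $\Gamma$. What remains decays like $r^{-3/4}$ after $r$ time steps, which is exactly enough.

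The main difficulty is that the interface is not Gaussian. We only know that $\dd$ is of size $\eta$ and has a Lipschitz constant of order one, so no pathwise comparison can gain anything. In Lemma~\ref{l:laws} we instead replace $\Phi$ by $\Psi^g$ during a last short instant, using the induction hypothesis at a \emph{smaller} scale, and we remove all remaining errors by an adapted shift of the noise.

Several ingredients have well-known precedents. The reduction of a local functional to a quadratic one is modelled on the second order Boltzmann--Gibbs principle of Gon\c{c}alves and Jara \cite{GJ}. The decomposition into conditional expectations is that of stochastic sewing \cite{Le}. The shift of the noise is the time-shifted Girsanov method of \cite{MRS}, and changing the dynamics during a last instant is in the spirit of \cite{FP}. A renormalisation group for KPZ systems, in the direction from equation to solution, appears in \cite{KM}. The notion of noise is adapted from Tsirelson \cite{Tsi}.

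The conjecture has no agreed formulation, and ours has limits. We need a polynomial rate, although its exponent may be arbitrarily small. We treat one space dimension only. Theorem~\ref{t:seq} is a criterion, and we do not verify it here for a specific particle system.

The paper is organised as follows. Section~\ref{s:flows} introduces flows and states the assumptions. Section~\ref{s:kpz} collects what we need from regularity structures. Section~\ref{s:noise} proves a concentration estimate and constructs the white noise. Section~\ref{s:step} contains the improvement of the exponent, Proposition~\ref{p:step}. The main results are stated and proved in Section~\ref{s:class}.

\section{Local flows}\label{s:flows}

Let $\T_\Lambda=\R/\Lambda\Z$ and $\T=\T_1$. Functions take values in $\R^d$. We write $P_t$ for $e^{t\partial_x^2}$ and for its kernel, and $[v]_\beta$ for the $\beta$-H\"older seminorm. The state space is $C(\T,\R^d)$ together with an absorbing point $\infty$. Any bound on a state includes the assertion that it is not $\infty$. A \emph{box} is a set $(s,t]\times I$, where $I$ is a half-open arc or the whole circle.

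\begin{definition}\label{d:flow}
A \textbf{noise} is a family of complete $\sigma$-fields $\F(B)$, indexed by boxes, with the following property. If $B$ is the disjoint union of two boxes $B_1,B_2$, then $\F(B_1)$ and $\F(B_2)$ are independent and generate $\F(B)$. We write $\F_t$ for the $\sigma$-field generated by the boxes before time $t$.

A \textbf{flow} is a family of random maps $\Phi_{s,t}$ of the state space, $s\le t$, such that:
\begin{enumerate}
\item $\Phi_{s,t}$ is jointly measurable with respect to $\F((s,t]\times\T)$ and the state;
\item $\Phi_{s,s}$ is the identity, and $\Phi_{r,t}(\Phi_{s,r}(v))=\Phi_{s,t}(v)$ almost surely for each $v$;
\item $\Phi_{s,t}(v+c)=\Phi_{s,t}(v)+c$ almost surely, for each $v$ and each $c\in\R^d$;
\item the finite-dimensional distributions are invariant under translations of time and space.
\end{enumerate}
\end{definition}

All our estimates are asymptotic in a length scale $\ell\to0$. A quantity is \emph{negligible} if it is $O(\ell^N)$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability, uniformly in the parameters involved. Since $\Phi_{s,t}$ is independent of $\F_s$, an estimate which is uniform over deterministic $v$ in some set also applies to an $\F_s$-measurable $v$ lying in that set w.o.p. We use this without further comment. We write $X^\flat$ for the projection of $X\in\R^d$ onto the ball of radius $1/\ell$, with $\infty^\flat=0$.

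Initial conditions are taken in the sets
\[
\B_a(\ell)=\{v:[v]_{1/2-a}\le\ell^{-a}\},
\]
which shrink as $a$ decreases. In the next three assumptions, $a_0,\theta_0\in(0,1/20]$ are fixed and $\Phi=\Phi_{s,s+\ell^2}$. For every $\kappa\in(0,1/2)$ and every $N$, the statements are required to hold w.o.p., uniformly in $s\in\R$, $x\in\T$ and $v,v'\in\B_{a_0}(\ell)$.

\begin{assumption}[Small scales]\label{a:small}
One has
\begin{gather}
\|\Phi(0)\|_\infty\le\ell^{1/2-\kappa},\qquad[\Phi(v)-P_{\ell^2}v]_{1/2-\kappa}\le\ell^{-\kappa},\label{e:reg}\\
\|\Phi(v)-P_{\ell^2}v-\Phi(0)\|_\infty\le\ell^{1/2+\theta_0}.\label{e:lin}
\end{gather}
\end{assumption}

\begin{assumption}[Continuity]\label{a:lip}
One has $\|\Phi(v)-\Phi(v')\|_\infty\le\ell^{-\kappa}\|v-v'\|_\infty+\ell^N$.
\end{assumption}

\begin{assumption}[Locality]\label{a:loc}
Let $I$ be the arc of radius $\ell^{1-\kappa}$ around $x$. If $v=v'$ on $I$, then $|\Phi(v)(x)-\Phi(v')(x)|\le\ell^N$. Moreover $\Phi(v)(x)$ is within $\ell^N$ of an $\F((s,s+\ell^2]\times I)$-measurable random variable.
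\end{assumption}

\begin{assumption}[Non-degeneracy]\label{a:nondeg}
For every unit vector $e\in\R^d$ there is $c>0$ such that $\liminf_{\ell\to0}\mathbb P\big(|e\cdot\Phi_{0,\ell^2}(0)(0)|\ge c\,\ell^{1/2}\big)>0$.
\end{assumption}

\begin{remark}\label{r:mono}
Let $d=1$ and suppose that $\Phi$ is monotone, meaning that $v\le v'$ implies $\Phi_{s,t}(v)\le\Phi_{s,t}(v')$ almost surely when both are finite. Then invariance under height shifts makes $\Phi_{s,t}$ a contraction for the supremum norm. Assumption~\ref{a:lip} therefore follows from Assumption~\ref{a:small}.
\end{remark}

\begin{remark}
Randomness is essential. The deterministic flow of $\partial_tu=\partial_x^2u+|\partial_xu|$ satisfies Assumptions~\ref{a:small}--\ref{a:loc}, and its nonlinearity is not quadratic. Locality of the randomness is essential too. Adding an independent Brownian motion in time to the stochastic heat equation violates only the second half of Assumption~\ref{a:loc}.
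\end{remark}

A white noise $\xi$ is \emph{adapted} if $\xi(\varphi)$ is $\F(B)$-measurable whenever $\varphi$ is supported in $B$. It is \emph{standard} if its $d$ components are independent with unit intensity. The associated linear flow is
\[
Z_{s,t}(v)=P_{t-s}v+\int_s^tP_{t-r}\,\xi(dr).
\]
We call $\ell$ \emph{dyadic} if it is an integer power of $2$. Most of the work is done in the following setting, which includes discrete models.

\begin{definition}\label{d:seq}
An \textbf{admissible sequence} consists, for each $k$, of a noise, an adapted standard white noise $\xi^k$ and a flow $\Phi^k$. The flow need only be defined for times in $4^{-k}\Z$, and the law of $(\Phi^k,\xi^k)$ is invariant under translations by $4^{-k}\Z\times2^{-k}\Z$. We require \eqref{e:reg} and Assumptions~\ref{a:lip} and~\ref{a:loc} for dyadic rational times. For dyadic $\ell$ and $s\in\ell^2\Z$ we require
\begin{equation}\label{e:EW}
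\|\Phi^k_{s,s+\ell^2}(v)-Z_{s,s+\ell^2}(v)\|_\infty\le\ell^{1/2+\theta_0}\qquad\text{w.o.p., for }v\in\B_{a_0}(\ell).
\end{equation}
Here a quantity is called negligible if, after taking the supremum over the parameters and then $\limsup_{k\to\infty}$, it is $O(\ell^N)$ for every $N$.
\end{definition}

We suppress $k$ from the notation. For each $\ell$, our arguments use the hypotheses for finitely many durations only, so $k$ can always be taken large depending on $\ell$.

Finally, working \emph{in the units of scale $\ell$} means replacing $u$ by $\ell^{-1/2}u(\ell^2t,\ell x)$ and $\xi$ by $\ell^{3/2}\xi(\ell^2t,\ell x)$. The circle becomes $\T_{1/\ell}$, and $\B_a(\ell)$ becomes $\{[v]_{1/2-a}\le\ell^{-2a}\}$.

\section{Renormalised models and KPZ systems}\label{s:kpz}

Let $g=(\Gamma,b,c)$, where $\Gamma:\R^d\times\R^d\to\R^d$ is symmetric and bilinear, $b$ is a $d\times d$ matrix and $c\in\R^d$. We write $\tr\Gamma=\sum_i\Gamma(e_i,e_i)$. Let $\xi$ be a standard white noise on $\R\times\T_\Lambda$, $\Lambda\ge1$, and let $\xi_\varepsilon$ be its mollification by a kernel that is even in $x$. Consider
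\begin{equation}\label{e:kpz}
\partial_tu=\partial_x^2u+\Gamma(\partial_xu,\partial_xu)+b\,\partial_xu+c-C_\varepsilon(\Gamma)+\xi_\varepsilon.
\end{equation}
Here $C_\varepsilon(\Gamma)$ is the BPHZ counterterm for a fixed truncation of the heat kernel, which is even in $x$ and has small support. The trees of negative degree with an even number of noises are $\mathcal I'(\Xi)\mathcal I'(\Xi)$, the binary trees with four noises, and trees with two noises whose constants vanish by parity. Hence $C_\varepsilon(\Gamma)\in\R^d$ is the sum of a linear and a cubic function of $\Gamma$, and it depends on none of $b$, $c$ and $\Lambda$.

We use the following output of the black box. The statements on models are those of \cite{CH,HS}; they apply because every tree with at least two noises has degree greater than $-3/2$. The statements on solutions come from \cite[Sections~6--7]{Hai14} and \cite{BCCH}. For this particular system see also \cite{Hai13,FH,KM}.

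\begin{theorem}\label{t:box}
Give the noise the degree $-3/2-\kappa$, with $\kappa>0$ small. The BPHZ models of $\xi_\varepsilon$ converge in every $L^m$. The limit is stationary, and its restriction to a region depends only on $\xi$ in the unit neighbourhood of that region. In particular its norm $\mathfrak M$ over $[-1,2]\times\T_\Lambda$ satisfies $\E\,\mathfrak M^m\le C_m\Lambda$.

For initial conditions in $C^{1/4}$, the solutions of \eqref{e:kpz} converge in probability, up to an explosion time, to a flow $\Psi^g_{s,t}$. Almost surely, this flow is continuous in time and Lipschitz for the $C^{1/4}$ norm in a neighbourhood of any orbit that exists on a compact time interval.
\end{theorem}

We set $\Psi^g_{s,t}(v)=\infty$ after explosion, and also if $v\notin C^{1/4}$ and $s<t$.

\begin{lemma}\label{l:scale}
There is a polynomial $\pi$ of degree at most $3$, with $\pi(0)=0$, such that doubling the unit of length turns $\Psi^g$ into $\Psi^{\Sc g}$, where
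\[
\Sc(\Gamma,b,c)=\big(2^{1/2}\Gamma,\;2b,\;2^{3/2}c+\pi(\Gamma)\big).
\]
For $j\ge0$, the map $\Sc^j$ has Lipschitz constant $O(4^j)$ on the unit ball. On bounded sets, $\Sc^{-j}$ is Lipschitz uniformly in $j$ and $|\Sc^{-j}g|=O(2^{-j/2})$.
\end{lemma}

\begin{proof}
Rescaling \eqref{e:kpz} gives the same equation with parameter $\varepsilon/2$ and couplings $(2^{1/2}\Gamma,2b,2^{3/2}c)$, but with counterterm $2^{3/2}C_\varepsilon(\Gamma)$ in place of $C_{\varepsilon/2}(2^{1/2}\Gamma)$. A constant in the equation only adds a linear function of time to the solution. The solutions converge for both counterterms, so their difference converges for each $\Gamma$. This defines $\pi$. The bounds follow by iterating the formula for $\Sc$.
\end{proof}

We need quantitative information when the couplings are small. Set $E^g_{s,t}(v)=\Psi^g_{s,t}(v)-Z_{s,t}(v)$.

\begin{proposition}\label{p:kpz}
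There is an exponent $C$ with the following property. Let $\beta\in[9/20,1/2)$ and $\kappa\le1/2-\beta$, let $A$ be large enough depending on $\beta$ and $\kappa$, and let $\rho A^C\le1/2$. On the event $\{\mathfrak M\le A\}$, for $|g|,|g'|\le\rho$, $[v]_\beta,[v']_\beta\le A$ and $0\le s<t\le1$:
\begin{enumerate}
\item[(i)] $\|E^g_{s,t}(v)\|_\infty\le\rho A^C(t-s)^\beta$ and $[E^g_{s,t}(v)]_{1/2}\le\rho A^C$.
\item[(ii)] $\|E^g_{s,t}(v)-E^g_{s,t}(v')\|_\infty\le\rho A^C\|v-v'\|_\infty$.
\item[(iii)] $\|E^g_{0,1}(v)-E^{g'}_{0,1}(v)-W^{g-g'}(v)\|_\infty\le\rho A^C|g-g'|$. Here $W^g(v)$ is linear in $g$, is defined for all $g$ and all realisations of the model, and is bounded by $|g|(2+\mathfrak M+[v]_\beta)^C$ up to a constant.
\item[(iv)] For all $J\in\mathbb N$, $R\ge1$ and $x$, the value $\Psi^g_{s,t}(v)(x)$ is within $(\rho A^C)^J+C_JA^Ce^{-R^2/C_J}$ of a measurable function of $v|_{[x-R,x+R]}$ and of $\xi$ on $[-2,3]\times[x-R,x+R]$.
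\end{enumerate}
\end{proposition}

\begin{proof}
Let $\|\cdot\|_\eta$ be the norm of $\mathcal D^{3/4,\eta}$ after time $s$, in the sector of regularity $-1/2-\kappa$ that describes $\partial_xu$. The lift $H$ of $\partial_xu$ solves
\[
H=H^0(v)+\mathcal A\,N_g(H),\qquad N_g(H)=\Gamma(H,H)+bH+c.
\]
Here $H^0(v)$ lifts $\partial_xZ_{s,\cdot}(v)$, and $\mathcal A$ lifts the convolution with $\partial_xP$ from time $s$ on. With $\mathcal R$ the reconstruction operator, $E^g=P*\mathcal R\big(\mathbf 1_{>s}N_g(H)\big)$.

Heat kernel bounds give $\|H^0(v)\|_{\beta-1}\le A^C$, and $\|H^0(v)-H^0(v')\|_{-1}$ is at most a constant times $\|v-v'\|_\infty$. Let $\eta\in\{\beta-1,-1\}$. The product of elements of weights $\beta-1$ and $\eta$ has weight $\beta-1+\eta>-2$. The multiplication, reconstruction and Schauder estimates of \cite[Sections~6--7]{Hai14}, whose constants are polynomial in $\mathfrak M$, therefore give
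\[
\|\mathcal A(HH')\|_\eta+\|P*\mathcal R(\mathbf 1_{>s}HH')\|_{C^{\beta+1+\eta}}\le A^C\|H\|_{\beta-1}\|H'\|_\eta.
\]
The H\"older norm on the left is parabolic, and the linear and constant terms of $N_g$ obey similar bounds.

After increasing $C$, the fixed point map is thus a contraction with constant $\rho A^C$ on a ball of weight $\beta-1$. It follows that $E^g$ has $C^{2\beta}$ norm at most $\rho A^C$. It vanishes at time $s$, which gives (i). The estimate with $\eta=-1$, applied to the difference of two solutions, gives (ii). For (iii), set $W^g(v)=\big(P*\mathcal R(\mathbf 1_{>0}N_g(H^0(v)))\big)(1,\cdot)$. We have $\|H-H^0\|_{\beta-1}\le\rho A^C$, and $H$ is Lipschitz in $g$ with constant $A^C$, which gives the claim.

For (iv), replace $H$ by its $J$-th Picard iterate, at a cost $(\rho A^C)^J$. For large $R$, cut off every heat kernel in the resulting expression at spatial distance $R/(10J)$. This changes only the smooth part of the kernel, by a Gaussian tail. The result depends only on $v$ and on the model within distance $R/2$ of $x$. Bounded values of $R$ are covered by increasing $C_J$.
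\end{proof}

\begin{remark}\label{r:use}
We always apply this with $\Lambda\le\ell^{-2}$, and with $1/A$, $1/R$ and $\rho A^C$ bounded by positive powers of $\ell$. Then $\mathfrak M\le A$ w.o.p., and (iv) gives both halves of Assumption~\ref{a:loc} with radius $R$. To remove the dependence on $\xi$ outside the time interval $(s,t]$, subtract $v(x)$ from the local approximation, truncate, and take the conditional expectation given $\xi$ on $(s,t]\times\T_\Lambda$. Since $\Psi^g_{s,t}$ is measurable with respect to this part of $\xi$, the error remains negligible in every $L^m$.
\end{remark}

The couplings can be read off from the response to a slope. Let $\psi_R$ be a smooth scalar function supported in $[-2R,2R]$, with $\psi_R(y)=y$ on $[-R,R]$ and with derivative bounded uniformly in $R$.

\begin{lemma}\label{l:tilt}
Let $\Lambda=1/\ell$ and $M=\ell^{-\alpha}$ with $\alpha\in(0,1/20]$. Let $\zeta$ be zero or an independent copy of $Z_{0,n}(0)$ for some $n\le\Lambda^2$. There is a number $\nu$, with $|\nu|\le M^{1/2}$ for small $\ell$, such that for $p\in\R^d$ with $|p|\le1$,
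\begin{equation}\label{e:tilt}
\E\,W^g(p\psi_M+\zeta)(0)=\Gamma(p,p)+bp+c+\nu\tr\Gamma+|g|\cdot\mathrm{negligible}.
\end{equation}
Moreover, let $|g|,|g'|\le\ell^{\vartheta}$ with $\vartheta>0$, and let $\alpha$ be small enough in terms of $\vartheta$. Then
\begin{equation}\label{e:inj}
|g-g'|\le M\sup_{|p|\le1}\big|\E\,\Psi^g_{0,1}(p\psi_M)(0)^\flat-\E\,\Psi^{g'}_{0,1}(p\psi_M)(0)^\flat\big|+\mathrm{negligible}.
\end{equation}
The functions $p\psi_M$ belong to $\B_\alpha(\ell)$, expressed in the units of scale $\ell$.
\end{lemma}

\begin{proof}
For mollified noise, $W^g(v)$ is the integral against the heat kernel of $N_g(\partial_xZ_{0,\cdot}(v))$ minus a constant multiple of $\tr\Gamma$. The noise and $\zeta$ are centred, stationary in space, and have independent identically distributed components. Hence cross terms have mean zero, and the purely random terms contribute $\nu\tr\Gamma$. The part of $\nu$ coming from $\zeta$ is bounded, and the rest is $O(\Lambda^\epsilon)$ for every $\epsilon>0$ by the moment bounds on $\mathfrak M$. For $t\le1$ and $|y|\le M/2$ we have $\partial_xP_t\psi_M(y)=1$ up to a Gaussian tail. This proves \eqref{e:tilt}.

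The polynomial in \eqref{e:tilt} determines $g$ with a loss of at most a constant times $M^{1/2}$. Then \eqref{e:inj} follows from Proposition~\ref{p:kpz}(iii) with $A=M^2$, whose error term can be absorbed into the left hand side. Finally, $[p\psi_M]_{1/2-\alpha}=O(M^{1/2+\alpha})\le M^2$.
\end{proof}

\section{Construction of the noise}\label{s:noise}

We begin with the central limit bound for local martingale differences. All lengths, sizes and numbers of terms in it are assumed to be bounded by powers of $1/\ell$. A random field $X$ associated with a time interval $(s,t]$ is \emph{$\varrho$-local} if, for every $N$ and uniformly in $x$, the variable $X(x)$ is w.o.p.\ within $\ell^N$ of an $\F((s,t]\times(x-\varrho,x+\varrho])$-measurable variable.

\begin{lemma}\label{l:conc}
Let $(s_j,t_j]$ be disjoint intervals. Let $X_j=X_j(y_j;\cdot)$, where $y_j$ is $\F_{s_j}$-measurable and lies in a given set w.o.p. Suppose that, uniformly over deterministic $y$ in this set, the field $X_j(y;\cdot)$ is $\F((s_j,t_j]\times\T_\Lambda)$-measurable, centred and $\varrho$-local, and that $|X_j(y;x)|\le A$ w.o.p. Then, for deterministic $\varphi_j$ and every $m\ge2$,
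\[
\Big\|\sum_j\langle X_j,\varphi_j\rangle\Big\|_{L^m(\Omega)}\le\big(C_mA\varrho^{1/2}+\mathrm{negligible}\big)\Big(\sum_j\|\varphi_j\|_{L^2}^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Set $X_j=0$ when $y_j$ is outside the given set, at a negligible cost. By the inequalities of Burkholder and Minkowski, it suffices to treat one component of one term $\langle X,\varphi\rangle$, with $y$ deterministic and $m$ even. If $\varrho$ exceeds the length of the circle, use Cauchy--Schwarz.

Otherwise expand the $m$-th moment as an integral over points $x_1,\dots,x_m$. If one point is at distance more than $2\varrho$ from all the others, then $\E\prod_iX(x_i)$ is negligible. This is seen by replacing each factor by a truncated local approximation and using independence. In every case the expectation is at most $A^m$ plus a negligible amount.

Cut the circle into arcs of length between $\varrho/2$ and $\varrho$, and let $w_i$ be the $L^1$ norm of $\varphi$ on the $i$-th arc. Group the points of a configuration without isolated points into clusters. The integral of $\prod_i|\varphi(x_i)|$ over these configurations is then bounded by a sum of products of terms $\sum_iw_i^q$, with exponents $q\ge2$ adding up to $m$. This is at most $C_m(\sum_iw_i^2)^{m/2}\le C_m(\varrho\|\varphi\|_{L^2}^2)^{m/2}$.
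\end{proof}

\begin{proposition}\label{p:noise}
Let $\Phi$ be a flow satisfying Assumptions~\ref{a:small} and~\ref{a:loc}. There is an adapted white noise $\xi$, with some covariance matrix $\Sigma\ge0$, such that \eqref{e:EW} holds with $\theta_0/2$ in place of $\theta_0$. The law of $(\Phi,\xi)$ is invariant under spatial translations and dyadic rational time translations. Under Assumption~\ref{a:nondeg}, $\Sigma$ is invertible.
\end{proposition}

\begin{proof}
In this proof, $\kappa>0$ is arbitrarily small and may change from line to line, and so may the constants.

For dyadic $\ell$, let $V_j^\ell=\Phi_{j\ell^2,(j+1)\ell^2}(0)^\flat$, truncated pointwise. Its mean $\mu_\ell$ is independent of $j$ and $x$. By \eqref{e:reg}, the states reached from $0$ after one, two or three quarters of the time interval lie in $\B_{a_0}(\ell/2)$ w.o.p. Three applications of \eqref{e:lin} give, w.o.p.,
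\[
\Big\|V_j^\ell-\sum_{i=0}^3P_{(3-i)\ell^2/4}V^{\ell/2}_{4j+i}\Big\|_\infty\le3\ell^{1/2+\theta_0}.
\]
Taking means gives $|\mu_\ell-4\mu_{\ell/2}|\le C\ell^{1/2+\theta_0}$, and hence $|\mu_\ell|\le C\ell^{1/2+\theta_0}$. The fields
\[
X_j^\ell=V_j^\ell-\mu_\ell,\qquad\Delta_j^\ell=X_j^\ell-\sum_{i=0}^3P_{(3-i)\ell^2/4}X^{\ell/2}_{4j+i}
\]
are centred and $\ell^{1-\kappa}$-local. W.o.p.\ they are bounded by $\ell^{1/2-\kappa}$ and $C\ell^{1/2+\theta_0}$ respectively.

For a scalar $\varphi\in L^2(\R\times\T)$ with compact support, let $\varphi_j^\ell$ be its time average over the $j$-th interval. Set $\xi^\ell(\varphi)=\sum_j\langle X_j^\ell,\varphi_j^\ell\rangle$. Lemma~\ref{l:conc} gives
\begin{equation}\label{e:cauchy}
\|\xi^\ell(\varphi)\|_{L^m}\le C\ell^{-\kappa}\|\varphi\|_{L^2},\qquad
\|\xi^\ell(\varphi)-\xi^{\ell/2}(\varphi)\|_{L^m}\le C\ell^{-\kappa}\big(\ell^{\theta_0}\|\varphi\|_{L^2}+\omega_\varphi(\ell)\big),
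\end{equation}
where $\omega_\varphi(\ell)^2=\ell^2\sum_{j,i}\|P_{(3-i)\ell^2/4}\varphi_j^\ell-\varphi^{\ell/2}_{4j+i}\|_{L^2}^2$. Call $\varphi$ \emph{regular} if its $L^2$ modulus of continuity is bounded by a positive power. Then so is $\omega_\varphi$, and $\xi(\varphi)=\lim_{\ell\to0}\xi^\ell(\varphi)$ exists in every $L^m$. This construction commutes with the translations in the statement.

Let $B$ be a dyadic box of size $\ell_0^2\times\ell_0$. For $\ell\le\ell_0$ we have $\omega_{\mathbf 1_B}(\ell)^2\le C\ell_0^2\ell$, so $\|\xi(\mathbf 1_B)\|_{L^4}\le C\ell_0^{3/2-\kappa}$. Remove from $B$ the points within $2\ell^{1-\kappa}$ of its lateral boundary. By \eqref{e:cauchy} this changes $\xi^\ell(\mathbf 1_B)$ by $o(1)$, and by locality the result is within $o(1)$ of an $\F(B)$-measurable variable. Hence $\xi(\mathbf 1_B)$ is $\F(B)$-measurable.

The variables $\xi(\mathbf 1_B)$ are therefore centred, additive, independent on disjoint boxes and identically distributed on congruent ones. Subdividing $B$ and applying Lyapunov's central limit theorem shows that $\xi(\mathbf 1_B)$ is Gaussian with covariance $|B|\Sigma$, for a fixed matrix $\Sigma$. These variables define an adapted white noise. Its Wiener integral agrees with $\xi(\varphi)$ for regular $\varphi$. Indeed, the averages of $\varphi$ over dyadic boxes converge to $\varphi$ in $L^2$ with a uniform power modulus, so dominated convergence applies to the series in \eqref{e:cauchy}.

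Now let $(s,t]$ be one of the time intervals of scale $\ell_0$, with associated field $X^{\ell_0}$. Fix $x$ and take the regular function $\varphi(r,y)=P_{t-r}(x-y)\mathbf 1_{(s,t]}(r)$, so that $\xi(\varphi)=Z_{s,t}(0)(x)$. For $\ell\le\ell_0$ set
\[
Y^\ell=\sum_jP_{t-(j+1)\ell^2}X_j^\ell(x),
\]
the sum running over the intervals contained in $(s,t]$. Then $Y^{\ell_0}=X^{\ell_0}(x)$, and $Y^\ell-Y^{\ell/2}$ is the same sum with $\Delta_j^\ell$ in place of $X_j^\ell$. Bound the last term directly and the others by Lemma~\ref{l:conc}, using $\|P_r\|_{L^2}^2\le Cr^{-1/2}$. This gives
\[
\|Y^\ell-Y^{\ell/2}\|_{L^m}\le C\ell^{\theta_0-\kappa}\ell_0^{1/2},\qquad\|Y^\ell-\xi^\ell(\varphi)\|_{L^m}\le C\ell^{1/2-\kappa}.
\]
Summing over $\ell$, we get $\|X^{\ell_0}(x)-Z_{s,t}(0)(x)\|_{L^m}\le C\ell_0^{1/2+\theta_0-\kappa}$. Both fields are H\"older continuous w.o.p., so a union bound on a fine grid makes this uniform in $x$. Together with \eqref{e:lin} and the bound on $\mu_{\ell_0}$, this proves \eqref{e:EW} with exponent $\theta_0/2$.

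If $\Sigma e=0$, then $e\cdot Z_{s,t}(0)=0$, and \eqref{e:EW} contradicts Assumption~\ref{a:nondeg}.
\end{proof}

\section{The renormalisation step}\label{s:step}

Fix an admissible sequence. For $\theta\ge\theta_0$ consider the following statement.

\begin{quote}
$\mathbf P(\theta)$: There are $a>0$ and, for small dyadic $\ell$, deterministic couplings $g(\ell)$ with $|g(\ell)|\le\ell^{\theta_0/2}$, such that in the units of scale $\ell$, w.o.p.,
\[
\|\Phi_{j,j+1}(v)-\Psi^{g(\ell)}_{j,j+1}(v)\|_\infty\le\ell^\theta,
\]
uniformly in $j\in\Z$ and $v\in\B_a(\ell)$. The couplings may depend on $k$.
\end{quote}

By \eqref{e:EW}, $\mathbf P(\theta_0)$ holds with $g(\ell)=0$. Set $\delta=\theta_0/40$.

\begin{proposition}\label{p:step}
For every $\theta\ge\theta_0$, $\mathbf P(\theta)$ implies $\mathbf P\big((1+\delta/2)\theta\big)$.
\end{proposition}

The proof takes up the rest of this section. Given a small dyadic target scale $\ell'$, let $\ell$ be the largest dyadic number not exceeding $(\ell')^{1/(1-\delta)}$. We work in the units of scale $\ell$ and write
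\[
L=\ell'/\ell,\qquad n=L^2,\qquad\lambda=n^{-2},\qquad\eta=\ell^\theta,\qquad\rho=\ell^{\theta_0/2},\qquad M=\ell^{-\alpha}.
\]
Thus $n$ is comparable to $\rho^{-1/10}$, and $\eta\le\rho^2$.

The exponent $\alpha>0$ is chosen last. We write $X\lesssim Y$ if $|X|\le M^CY$ for small $\ell$, w.o.p.\ when $X$ is random. Here $C$ may depend on $\theta$ and $\theta_0$, but \emph{not} on $\alpha$. Only finitely many such exponents occur, so we may take $\alpha$ so small that each $M^C$ is below any given positive power of $1/\ell$. In particular, every $v$ with $[v]_{1/2-\alpha}\le M^{20}$ lies in $\B_a$ and $\B_{a_0}$ at all scales between $\lambda\ell$ and $L\ell$. We apply Proposition~\ref{p:kpz} with $\beta=1/2-\alpha$ and $A=M^{20}$.

Call $v$ \emph{tame} if $[v]_{1/2-\alpha}\le M^{10}$. By \eqref{e:reg} with $\kappa=\alpha$, if $[v]_{1/2-\alpha}\le M^{19}$ and $t\in\lambda^2\Z\cap(0,n]$, then w.o.p.
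\begin{equation}\label{e:tame}
[\Phi_{0,t}(v)]_{1/2-\alpha}\le[v]_{1/2-\alpha}+M^3.
\end{equation}
The same holds for $Z$. Call $g$ \emph{matching} if $|g|\le2\rho$ and the error
\[
D_j(v)=\Phi_{j,j+1}(v)-\Psi^g_{j,j+1}(v)
\]
satisfies $\|D_j(v)\|_\infty\lesssim\eta$, uniformly over tame $v$. By hypothesis, $g(\ell)$ is matching.

\subsection{The mean of the error}

\begin{lemma}\label{l:mean}
If $g$ is matching, there is a deterministic map $\dd:C(\T_{1/\ell},\R^d)\to\R^d$ such that, for all $v$ and $v'$,
\[
|\dd(v)|\lesssim\eta,\qquad|\dd(v)-\dd(v')|\lesssim\inf_{c\in\R^d}\sup_{[-M,M]}|v-v'-c|,
\]
and such that $\E D_j(v)(x)^\flat-\dd(v(x+\cdot))$ is negligible, uniformly in $j$, $x$ and tame $v$.
\end{lemma}

\begin{proof}
For tame $v$ let $\dd_0(v)=\E D_0(v)(0)^\flat$. Then $|\dd_0|\lesssim\eta$, and $\dd_0$ is unchanged by adding a constant to $v$. Let $\mathfrak r$ be a $1$-Lipschitz retraction of the circle onto $[-M,M]$. For tame $v,v'$, the function $v''=v+(v'-v)\circ\mathfrak r$ agrees with $v'$ on $[-M,M]$. It also satisfies $[v'']_{1/2-\alpha}\le3M^{10}$ and $\|v''-v\|_\infty\le\sup_{[-M,M]}|v-v'|$.

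Apply Assumptions~\ref{a:lip} and~\ref{a:loc} with $\kappa=\alpha$ to $\Phi$, and Proposition~\ref{p:kpz}(ii),(iv) to $\Psi^g$. This shows that $\dd_0$ satisfies the required Lipschitz bound on tame functions, up to a negligible additive error. Extend each component by the McShane formula, that is, by infimal convolution with the right hand side of the Lipschitz bound, and clip it at $\pm M^C\eta$. This defines $\dd$, and $\dd-\dd_0$ is negligible on tame functions.

The last claim follows from translation invariance when $x$ is a point of the lattice in Definition~\ref{d:seq}. It follows for all $x$ by H\"older continuity, since the mesh tends to zero as $k\to\infty$.
\end{proof}

We write $\dd(v)(x)=\dd(v(x+\cdot))$ and set $\dd(\infty)=0$. The next lemma is where the couplings are chosen, and where the nonlinearity turns out to be quadratic.

\begin{lemma}\label{l:gauss}
There is a matching $g$ whose functional $\dd$ satisfies, for tame $v$ and integers $1\le r\le n$,
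\[
|\E\,\dd(Z_{0,r}(v))|\lesssim\eta\,r^{-3/4}.
\]
\end{lemma}

\begin{proof}
\emph{Expansion in the slope.} Let $g$ be any matching coupling. Write $Z_r=Z_{0,r}(0)$ and $f_r(w)=\E\,\dd(w+Z_r)$. The Fourier mode of $Z_r$ with wave number $\omega$ has variance $(1-e^{-2r\omega^2})/(2\omega^2)$. For $r\ge1$ this is at least a constant times $(1+\omega^2)^{-1}$. The Cameron--Martin norm of $Z_r$ is thus bounded by a constant times the $H^1$ norm. By the Cameron--Martin formula, the derivatives of $f_r$ of order at most three in $H^1$ directions are bounded by a constant times $\sup|\dd|\lesssim\eta$.

Let $q_r$ be the second order Taylor polynomial at zero of $p\mapsto f_r(p\psi_M)$. Its coefficients are $\lesssim\eta$. The value $f_r(w)$ depends only on $w|_{[-M,M]}$, modulo constants. For $w\in C^2$, the function $w-w(0)-w'(0)\psi_M$ can be extended from $[-M,M]$ with $H^1$ norm $\lesssim\sup_{[-M,M]}|w''|$. Therefore
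\begin{equation}\label{e:taylor}
|f_r(w)-q_r(w'(0))|\lesssim\eta\Big(|w'(0)|^3+\sup_{[-M,M]}|w''|\Big).
\end{equation}

\emph{Choice of the couplings.} Apply this first to $g(\ell)$, and denote the resulting objects by $f^\circ_r$ and $q^\circ_r$. By \eqref{e:tilt} with $\zeta=Z_n$, there is $h$ with $|h|\lesssim\eta$ such that $\E W^h(p\psi_M+Z_n)(0)=q^\circ_n(p)$ for $|p|\le1$, up to a negligible error. Set $g=g(\ell)+h$.

By Proposition~\ref{p:kpz}(iii), passing from $g(\ell)$ to $g$ changes $D_0(v)$ by $-W^h(v)$, up to an error $\lesssim\rho\eta$. Hence $g$ is matching. From now on $\dd$, $f_r$ and $q_r$ refer to $g$. Since $p\psi_M+Z_n$ is tame w.o.p., \eqref{e:taylor} for $f_n^\circ$ gives, for $|p|\le1$,
\begin{equation}\label{e:tuned}
|f_n(p\psi_M)|\lesssim|f^\circ_n(p\psi_M)-q_n^\circ(p)|+\rho\eta\lesssim\eta\,(|p|^3+\rho).
\end{equation}

\emph{Shorter times.} In law, $Z_n=Z_r+P_r\tilde Z$, where $\tilde Z$ is an independent copy of $Z_{n-r}$. Hence $f_n(p\psi_M)=\E f_r(p\psi_M+P_r\tilde Z)$. The vector $G=(P_r\tilde Z)'(0)$ is centred Gaussian with covariance $s_r\,\mathrm{Id}$, where $s_r=O(r^{-1/2})$. Also $\E\sup_{[-M,M]}|(P_r\tilde Z)''|\lesssim r^{-3/4}$. From \eqref{e:taylor}, \eqref{e:tuned} and $\rho\le1/n$ we obtain
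\[
|\E\,q_r(p+G)|\lesssim\eta\,r^{-3/4}\qquad\text{for }|p|\le r^{-1/4}.
\]
The polynomial on the left differs from $q_r(p)$ by $s_r$ times the trace of the quadratic part of $q_r$. It follows, successively for $i=2,1,0$, that the coefficients of degree $i$ of $q_r$ are $\lesssim\eta\,r^{(i-3)/4}$.

If $v$ is tame, then $w=P_rv$ satisfies $\|w'\|_\infty\lesssim r^{-1/4}$ and $\|w''\|_\infty\lesssim r^{-3/4}$. One more application of \eqref{e:taylor} gives $|f_r(P_rv)|\lesssim\eta\,r^{-3/4}$, which is the claim.
\end{proof}

For the rest of the section, $g$ and $\dd$ are those of Lemma~\ref{l:gauss}.

\subsection{Comparison of laws}

\begin{lemma}\label{l:laws}
For tame $v$ and integers $1\le r\le n$, one has $|\E\,\dd(\Phi_{0,r}(v))-\E\,\dd(Z_{0,r}(v))|\lesssim\eta/n$.
\end{lemma}

\begin{proof}
Let $t_i=r-4^{-i}\lambda^2$ for $i\ge0$. Let $\hat\Psi$ be the KPZ flow with the couplings $g(\lambda\ell)$ that $\mathbf P(\theta)$ provides at scale $\lambda\ell$, expressed in our units. Set
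\[
y_0=\Phi_{0,t_0}(v),\qquad y_i=\hat\Psi_{t_0,t_i}(y_0),\qquad y=\hat\Psi_{t_0,r}(y_0).
\]
The interval $(t_0,r]$ is one time step at scale $\lambda\ell$. By \eqref{e:tame} and $\mathbf P(\theta)$ at that scale, w.o.p.
\[
\|\Phi_{0,r}(v)-y\|_\infty\le\lambda^{1/2}(\lambda\ell)^\theta\le\eta/n.
\]
By the Lipschitz bound on $\dd$, it suffices to prove the lemma with $y$ in place of $\Phi_{0,r}(v)$.

Define the $\F_{t_i}$-measurable errors
\[
\ee_0=y_0-Z_{0,t_0}(v),\qquad\ee_i=y_i-Z_{t_{i-1},t_i}(y_{i-1})\quad(i\ge1).
\]
The interval $(0,t_0]$ consists of at most $n^5$ steps at scale $\lambda\ell$. By \eqref{e:EW} and \eqref{e:tame}, each contributes at most $\lambda^{1/2}\rho^2$ to $\ee_0$. Thus $\|\ee_0\|_\infty\le n^4\rho^2$ w.o.p.

Let $i_*$ be the first index with $2^{-i_*}\le\eta/n$, and set $\ee_*=y-Z_{t_{i_*},r}(y_{i_*})$. Note that $4^{\alpha i_*}\lesssim1$ and $i_*\lesssim1$. Proposition~\ref{p:kpz}(i), applied at scale $\lambda\ell$, controls the H\"older seminorms of the $y_i$ and gives
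\[
\|\ee_i\|_\infty\lesssim\rho\lambda^{1/2}2^{-i}\quad(1\le i\le i_*),\qquad\|\ee_*\|_\infty\lesssim\eta/n.
\]
By construction,
\begin{equation}\label{e:y}
y=Z_{0,r}(v)+\sum_{i=0}^{i_*}P_{r-t_i}\ee_i+\ee_*.
\end{equation}

Replace $\ee_i$ by zero when it violates its bound, which affects only an event of negligible probability. Define the adapted shift
\[
\gamma(s,x)=\sum_{i=0}^{i_*}\frac{\mathbf 1_{(t_i,t_{i+1}]}(s)}{t_{i+1}-t_i}\,\mathbf 1_{[-2M,2M]}(x)\,(P_{s-t_i}\ee_i)(x).
\]
Without the spatial cutoff, $\int_0^rP_{r-s}\gamma(s)\,ds$ would equal the sum in \eqref{e:y}. Since $r-t_0\le1$, the cutoff has a negligible effect on $[-M,M]$. So on this interval $y$ agrees w.o.p., up to an error $\lesssim\eta/n$, with the linear solution started from $v$ and driven by $\xi+\gamma$.

The shift satisfies the deterministic bound
\[
\|\gamma\|_{L^2}^2\lesssim\frac{n^8\rho^4}{\lambda^2}+\sum_{i=1}^{i_*}\frac{\rho^2\lambda\,4^{-i}}{\lambda^2\,4^{-i}}\lesssim n^{12}\rho^4+n^2\rho^2\lesssim n^{-2}.
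\]
By Girsanov's theorem and Pinsker's inequality, the laws of $\xi+\gamma$ and $\xi$ are at total variation distance $\lesssim1/n$. Since $|\dd|\lesssim\eta$, the lemma follows.
\end{proof}

\subsection{Summation of the errors}

\begin{lemma}\label{l:sum}
Let $[v]_{1/2-\alpha}\le M^2$ and $u_j=\Phi_{0,j}(v)$. Then
\[
\Big\|\sum_{j=0}^{n-1}P_{n-1-j}D_j(u_j)\Big\|_\infty\lesssim\eta\,n^{1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:tame}, w.o.p.\ $[u_j]_{1/2-\alpha}\le M^5$ for all $j\le n$. The term $j=n-1$ is $\lesssim\eta$. The remaining sum is Lipschitz in space, so by a union bound on a fine grid it suffices to bound it at one point $x_0$. Let $\varphi_j=P_{n-1-j}(x_0-\cdot)$ for $j\le n-2$. Then $\sum_j\|\varphi_j\|_{L^2}^2=O(n^{1/2})$.

The fields $D_j(u_j)^\flat-\E[D_j(u_j)^\flat\,|\,\F_j]$ satisfy the hypotheses of Lemma~\ref{l:conc} with $A\lesssim\eta$ and $\varrho\lesssim1$. They contribute $\lesssim\eta\,n^{1/4}$. By Lemma~\ref{l:mean}, it remains to bound $\sum_j\langle\dd(u_j),\varphi_j\rangle$.

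For $r\in\{0,1,2,4,\dots,n\}$ set $r^+=\max(1,2r)$ and
\[
F_{j,r}=\E\big[\dd(u_j)\,\big|\,\F_{\max(j-r,0)}\big].
\]
The flow property and Lemmas~\ref{l:gauss} and~\ref{l:laws} give
\begin{equation}\label{e:decay}
\|F_{j,r}\|_\infty\lesssim\eta\,(1+\min(r,j))^{-3/4}.
\end{equation}
We telescope:
\[
\dd(u_j)=F_{j,n}+\sum_{r<j}(F_{j,r}-F_{j,r^+}).
\]
The first terms contribute $\lesssim\eta\sum_j(1+j)^{-3/4}\lesssim\eta\,n^{1/4}$.

Fix $r$. For $j>r$, let $X_j=F_{j,r}-F_{j,r^+}$ and $s_j=\max(j-r^+,0)$. This is a function of $u_{s_j}$ and of the noise in the time interval $(s_j,j]$. Freeze $u_{s_j}=v'$ with $[v']_{1/2-\alpha}\le M^5$. Then $X_j$ is centred, and by \eqref{e:decay} it is $\lesssim\eta\,(r^+)^{-3/4}$.

We claim that $X_j$ is $\varrho$-local with $\varrho\lesssim(r^+)^{1/2}$. By \eqref{e:tame}, $\Phi_{s_j,j}(v')$ is within $\ell^N$ of its piecewise linear interpolation on a grid of polynomially small mesh. Apply Assumption~\ref{a:loc} at each grid point, and then the Lipschitz bound on $\dd$. This shows that $\dd(\Phi_{s_j,j}(v'))$ is $\varrho$-local. Taking a conditional expectation given $\F_{j-r}$ preserves this, by the independence property of the noise. The claim follows.

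Split the indices $j$ into their $r^+$ residue classes modulo $r^+$. Within one class the intervals $(s_j,j]$ are disjoint, so Lemma~\ref{l:conc} applies. By Cauchy--Schwarz over the classes,
\[
\sum_j\langle X_j,\varphi_j\rangle\lesssim\eta\,(r^+)^{-3/4}\cdot(r^+)^{1/4}\cdot(r^+)^{1/2}\Big(\sum_j\|\varphi_j\|_{L^2}^2\Big)^{1/2}\lesssim\eta\,n^{1/4}.
\]
There are $O(\log n)$ values of $r$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
Let $v\in\B_\alpha(\ell')$. In our units $[v]_{1/2-\alpha}\le M^2$. Set $u_j=\Phi_{0,j}(v)$ and $\bar u_j=\Psi^g_{0,j}(v)$. In the units of scale $\ell'$ the couplings become $g'=\Sc^{\log_2L}g$, and $|g'|=O(n\rho)$ by Lemma~\ref{l:scale}. Proposition~\ref{p:kpz}(i) at scale $\ell'$ shows that w.o.p.\ all $\bar u_j$ with $j\le n$ are tame. We have
\[
u_{j+1}-\bar u_{j+1}=P_1(u_j-\bar u_j)+D_j(u_j)+\big(E^g_{j,j+1}(u_j)-E^g_{j,j+1}(\bar u_j)\big).
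\]
By Proposition~\ref{p:kpz}(ii), the last bracket is $\lesssim\rho\|u_j-\bar u_j\|_\infty$. Since $n\rho$ is a positive power of $\ell$, Gronwall's lemma gives $\|u_j-\bar u_j\|_\infty\lesssim n\eta$. Inserting this bound back and using Lemma~\ref{l:sum},
\[
\|u_n-\bar u_n\|_\infty\lesssim\eta\,n^{1/4}+n^2\rho\,\eta\lesssim\eta\,L^{1/2}.
\]
In the units of scale $\ell'$, heights are divided by $L^{1/2}$. So one step of $\Phi$ differs from one step of $\Psi^{g'}$ by at most $M^C\eta$. As $\eta\le(\ell')^{\theta/(1-\delta)}$, this is at most $(\ell')^{(1+\delta/2)\theta}$ once $\alpha$ is small enough. By invariance in time, the same holds for every step.

It remains to bound $g'$. By what we have just proved and \eqref{e:EW}, one step of $\Psi^{g'}$ is w.o.p.\ within $2(\ell')^{\theta_0}$ of one step of $Z=\Psi^0$, on $\B_\alpha(\ell')$. Then \eqref{e:inj} at scale $\ell'$ gives $|g'|\le(\ell')^{\theta_0/2}$. Thus $\mathbf P((1+\delta/2)\theta)$ holds, with $\alpha$ in place of $a$ and $g'$ in place of $g(\ell')$.
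\end{proof}

\section{Classification}\label{s:class}

We first identify the limits of admissible sequences. In the following statement, $\Psi^g$ is the flow on $\T$ driven by $\xi^k$, and its law does not depend on $k$.

\begin{theorem}\label{t:seq}
Let $(\Phi^k,\xi^k)$ be an admissible sequence. There is $\beta<1/2$ such that every subsequence has a further subsequence and couplings $g$ with the following property. For all $v\in C^\beta$, dyadic rational $s<t$ and $\epsilon>0$,
\[
\mathbb P\Big(\Psi^g_{s,t}(v)\ne\infty\ \text{ and }\ \|\Phi^k_{s,t}(v)-\Psi^g_{s,t}(v)\|_\infty>\epsilon\Big)\longrightarrow0.
\]
The norm is understood to be infinite if $\Phi^k_{s,t}(v)=\infty$.
\end{theorem}

\begin{proof}
\emph{The couplings converge.} Finitely many applications of Proposition~\ref{p:step} give $\mathbf P(21)$. Pass to a subsequence along which $g(\ell)$ converges as $k\to\infty$ for every dyadic $\ell$. By Proposition~\ref{p:kpz}(iii) we may replace $g(\ell)$ by its limit, and $\mathbf P(20)$ still holds, after decreasing $a$ if necessary.

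Apply $\mathbf P(20)$ to four consecutive steps at scale $\ell$, using \eqref{e:reg} and Proposition~\ref{p:kpz}(ii). In the units of scale $2\ell$, one step of $\Phi$ is then within $O(\ell^{20})$ of $\Psi^{\Sc g(\ell)}$, on $\B_\alpha(2\ell)$ for small $\alpha$. It is also within $O(\ell^{20})$ of $\Psi^{g(2\ell)}$. By \eqref{e:inj}, $|\Sc g(\ell)-g(2\ell)|\le\ell^{19}$.

By Lemma~\ref{l:scale}, the sequence $\Sc^jg(2^{-j})$ has increments $O(2^{-17j})$. It converges to some $g$, and $|\Sc^{-j}g-g(2^{-j})|=O(2^{-17j})$. Use Proposition~\ref{p:kpz}(iii) again and return to the original units. We find $a\in(0,a_0]$, independent of the subsequence, such that w.o.p.
\begin{equation}\label{e:fine}
\|\Phi_{s,s+\ell^2}(v)-\Psi^g_{s,s+\ell^2}(v)\|_\infty\le\ell^{16}
\end{equation}
for dyadic $\ell$, $s\in\ell^2\Z$ and $v\in\B_a(\ell)$. Let $\beta=1/2-a$. Both terms in \eqref{e:fine} have $\beta$-H\"older seminorm $O(\ell^{-a})$ w.o.p. By interpolation, their distance in $C^{1/4}$ is at most $\ell^6$.

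\emph{The errors are summable.} Fix $v\in C^\beta$ and take $s=0$. Let $t_j=j\ell^2$, $u_j=\Phi_{0,t_j}(v)$ and $\bar u_j=\Psi^g_{0,t_j}(v)$. Outside an event of negligible probability, the following holds for every $j$ with $t_j<t$. If $u_j\in\B_a(\ell)$, then
\begin{equation}\label{e:onestep}
\|u_{j+1}-\Psi^g_{t_j,t_{j+1}}(u_j)\|_{C^{1/4}}\le\ell^6,\qquad[u_{j+1}-P_{\ell^2}u_j]_\beta\le\ell^{-a/2}.
\end{equation}
The second bound is \eqref{e:reg} with $\kappa=a/2$.

On the event $\Psi^g_{0,t}(v)\neq\infty$, the orbit of $v$ is bounded in $C^\beta$ on $[0,t]$, by Proposition~\ref{p:kpz}(i) at a small enough scale. By Theorem~\ref{t:box}, the flow $\Psi^g$ is Lipschitz in a $C^{1/4}$ neighbourhood of this orbit. The bound, the Lipschitz constant and the inverse radius of the neighbourhood are finite random variables whose laws do not depend on $k$. They are at most $\ell^{-a/2}$, except on an event whose probability tends to zero with $\ell$.

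We show by induction that, outside these events, $u_j\in\B_a(\ell)$ and $\|u_j-\bar u_j\|_{C^{1/4}}\le\ell^3$. Suppose this holds up to $j$. Write
\[
u_{j+1}-\bar u_{j+1}=\sum_{i\le j}\Big(\Psi^g_{t_{i+1},t_{j+1}}(u_{i+1})-\Psi^g_{t_{i+1},t_{j+1}}\big(\Psi^g_{t_i,t_{i+1}}(u_i)\big)\Big).
\]
By \eqref{e:onestep}, its $C^{1/4}$ norm is at most $t\,\ell^{-2}\ell^{-a/2}\ell^6\le\ell^3$. Moreover,
\[
[u_{j+1}]_\beta\le[\bar u_j]_\beta+C\ell^{-1}\|u_j-\bar u_j\|_\infty+\ell^{-a/2}\le\ell^{-a}.
\]
This completes the induction. Letting $k\to\infty$ and then $\ell\to0$ proves the theorem.
\end{proof}

We can now prove the main result. For a symmetric positive definite matrix $\sigma$, the flow $v\mapsto\sigma\Psi^{g}_{s,t}(\sigma^{-1}v)$ solves an equation of the form \eqref{e:intro}, with couplings obtained from $g$ by the same change of variables. Every equation of that form arises in this way.

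\begin{theorem}\label{t:main}
Let $\Phi$ be a flow satisfying Assumptions~\ref{a:small}--\ref{a:nondeg}. There are an adapted standard white noise $\xi$, a symmetric positive definite matrix $\sigma$, couplings $g=(\Gamma,b,c)$ and $\beta<1/2$ such that, for all $s<t$ and $v\in C^\beta$,
\[
\Phi_{s,t}(v)=\sigma\,\Psi^g_{s,t}(\sigma^{-1}v)\qquad\text{almost surely on }\{\Psi^g_{s,t}(\sigma^{-1}v)\ne\infty\}.
\]
The pair $(\sigma,g)$ is determined by the law of $\Phi$. Conversely, for every such $\sigma$ and $g$, the right hand side defines a flow satisfying Assumptions~\ref{a:small}--\ref{a:nondeg}.
\end{theorem}

\begin{proof}
Proposition~\ref{p:noise} provides a white noise with invertible covariance $\Sigma$. Set $\sigma=\Sigma^{1/2}$ and conjugate $\Phi$ by $\sigma$. After decreasing $a_0$ and $\theta_0$, the assumptions still hold and the noise is standard. The constant sequence $(\Phi,\xi)$ is then admissible. Theorem~\ref{t:seq} gives the identity for dyadic rational $s$ and $t$.

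For general times, take dyadic rationals $s'\downarrow s$ and $t'\uparrow t$, and write $\Phi_{s,t}=\Phi_{t',t}\circ\Phi_{s',t'}\circ\Phi_{s,s'}$. By Assumption~\ref{a:small} and interpolation, $\Phi_{s,s'}(v)$ belongs to $C^\beta$ with probability tending to one, and converges to $v$ in $C^{1/4}$ in probability. The middle factor equals $\Psi^g_{s',t'}$ before explosion. Let $s'\downarrow s$ first, using the continuity of $\Psi^g$. This gives $\Phi_{s,t'}(v)=\Psi^g_{s,t'}(v)$ before explosion. These states are bounded in $C^\beta$ on the event $\Psi^g_{s,t}(v)\neq\infty$, so Assumption~\ref{a:small} allows us to let $t'\uparrow t$.

For uniqueness, the limit law of $\ell^{-1/2}\Phi_{0,\ell^2}(0)(0)$ along dyadic $\ell$ determines $\sigma$. Suppose that $g$ and $g'$ both represent the law of $\Phi$. At scale $\ell=2^{-j}$, explosion within one step has negligible probability. Hence \eqref{e:inj} shows that $\Sc^{-j}g-\Sc^{-j}g'$ is negligible. By Lemma~\ref{l:scale}, $g=g'$.

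For the converse we may take $\sigma=\mathrm{Id}$. Given $\ell$, work in the units of the dyadic scale in $[\ell,2\ell)$. By Lemma~\ref{l:scale} the couplings are $O(\ell^{1/2})$ there. Apply Proposition~\ref{p:kpz} with $\beta=1/2-a_0$ and $A=\ell^{-3a_0}$, where $a_0$ is so small that $\rho A^C\le\ell^{1/4}$. Then (i) and Gaussian bounds on $Z$ give Assumptions~\ref{a:small} and~\ref{a:nondeg}. Assumption~\ref{a:lip} follows from (ii), and Assumption~\ref{a:loc} from (iv) and Remark~\ref{r:use}.
\end{proof}

\begin{corollary}\label{c:scalar}
Let $d=1$. Let $\Phi$ be a monotone flow whose law is invariant under $x\mapsto-x$, and which satisfies Assumptions~\ref{a:small}, \ref{a:loc} and~\ref{a:nondeg}. There are $\beta<1/2$, $\sigma>0$, $\Gamma,c\in\R$ and an adapted standard white noise $\xi$ such that, for all $v\in C^\beta$ and $t>0$, almost surely
\[
\Phi_{0,t}(v)=ct+h(t,\cdot).
\]
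Here $h$ is the Cole--Hopf solution of $\partial_th=\partial_x^2h+\Gamma(\partial_xh)^2+\sigma\xi$ with initial condition $v$, or the solution of the linear equation if $\Gamma=0$.
\end{corollary}

\begin{proof}
Assumption~\ref{a:lip} holds by Remark~\ref{r:mono}, so Theorem~\ref{t:main} applies. The reflected flow has couplings $(\Gamma,-b,c)$, so $b=0$ by uniqueness. For $d=1$, $b=0$ and $\Gamma\neq0$, the flow $\Psi^g$ is the Cole--Hopf solution plus a linear function of time \cite{Hai13}. In particular it never explodes.
\end{proof}

\end{document}
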